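\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hol}{hol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Admissible twists and the finite quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

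\begin{document}

\begin{abstract}
We show that the mapping class group of a closed surface of genus at least four is not determined by its finite quotients. It has a subgroup of infinite index, generated by finitely many Dehn twists, whose inclusion induces an isomorphism of profinite completions. The subgroup is modeled on the framed mapping class groups of Calderon and Salter, with winding numbers replaced by holonomy in a group that has no finite quotients. The same construction shows that no algorithm can decide whether a finite set of Dehn twists generates the mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{profinite completion} $\widehat H$ of a group $H$ is the inverse limit of its finite quotients. A finitely generated, residually finite group $H$ is \emph{profinitely rigid} if every finitely generated, residually finite group with completion isomorphic to $\widehat H$ is isomorphic to $H$. It is \emph{Grothendieck rigid} if there is no proper finitely generated subgroup $\Gamma<H$ for which $\widehat\Gamma\to\widehat H$ is an isomorphism. The second notion comes from a question of Grothendieck \cite{Groth}; see \cite{Reid} for a survey of both.

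The mapping class group $\Mod_g$ of a closed oriented surface of genus $g$ is finitely presented and residually finite \cite{Grossman}, so one can ask whether it is rigid in either sense. We know of no earlier answer for any $g\ge2$. Our first theorem shows that for $g\ge4$ both answers are negative.

\begin{maintheorem}\label{thm:A}
Let $g\ge4$. There is a subgroup $\Gamma<\Mod_g$ of infinite index, generated by finitely many Dehn twists about nonseparating curves, whose inclusion induces an isomorphism $\widehat\Gamma\cong\widehat{\Mod_g}$.
\end{maintheorem}

The proof needs no description of the finite quotients of $\Mod_g$. In particular, it does not use the congruence subgroup property.

\begin{corollary}\label{cor:rigid}
For $g\ge4$, neither $\Mod_g$ nor any of its finite-index subgroups is profinitely rigid or Grothendieck rigid.
\end{corollary}

\begin{proof}
Let $H\le\Mod_g$ have finite index. The group $\Gamma\cap H$ is finitely generated and residually finite, and it has infinite index in $H$. The completions of $\Gamma\cap H$ and $H$ are the same open subgroup of $\widehat\Gamma=\widehat{\Mod_g}$. By a theorem of Irmak \cite{Irmak}, every injective homomorphism $H\to\Mod_g$ is conjugation by a homeomorphism, so its image has finite index. Hence $\Gamma\cap H\not\cong H$.
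\end{proof}

\para{Application: deciding generation} There are many sufficient conditions for a set of Dehn twists to generate $\Mod_g$ or a subgroup of finite index; see for instance \cite{CS,Salter}. Our second theorem says that no effective condition can be both necessary and sufficient.

\begin{maintheorem}\label{thm:B}
Fix $g\ge4$. No algorithm takes a finite set of Dehn twists about nonseparating curves, written as words in fixed generators of $\Mod_g$, and decides whether it generates $\Mod_g$. Likewise, no algorithm decides whether it generates a subgroup of finite index.
\end{maintheorem}

\para{The invariant: nonabelian holonomy} A framing of a surface gives each oriented curve a winding number. Calderon and Salter \cite{CS} call a nonseparating curve \emph{admissible} when this number is zero. They prove that in genus at least five, the stabilizer of a framing is generated by finitely many twists about admissible curves, although it has infinite index. Their main tool is the group of maps that push one side of a curve around the surface. They assemble the framing-preserving pushes from those supported on smaller subsurfaces, and then use a criterion from \cite{Salter} to pass from one push subgroup to all admissible twists.

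We follow this plan with a different invariant. The framing is replaced by a regular cover with deck group $G$, and a nonseparating curve is admissible when its holonomy is trivial. The pushes that preserve the cover form a normal subgroup of the full push subgroup, with quotient $G$. In this way properties of $G$ become properties of a subgroup of $\Mod_g$.

\begin{maintheorem}\label{thm:C}
Let $g\ge4$, and let $G$ be a finitely presented group with a chosen pair of generators. The subgroup $\Gamma(G)\le\Mod_g$ of Definition \ref{def:Gamma} has the following properties.

\noindent (I) It is finitely generated and has index at least $|G|$. It equals $\Mod_g$ if $G$ is trivial.

\noindent (II) If $G$ is perfect, it is generated by finitely many twists about admissible curves.

\noindent (III) If $G$ has no nontrivial finite quotient and $H_2(G;\Z)=0$, then $\widehat{\Gamma(G)}\to\widehat{\Mod_g}$ is an isomorphism.
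\end{maintheorem}

\begin{remark}
Our method does not reach genus $2$ or $3$; the bound $g\ge4$ enters through \eqref{eq:labels}. We also do not know whether the subgroup in Theorem \ref{thm:A} can be taken finitely presented. Thus we do not decide whether $\Mod_g$ is profinitely rigid among finitely presented groups.
\end{remark}

\para{Context} Platonov and Tavgen' \cite{PT} showed that a direct product of two free groups need not be Grothendieck rigid. Their subgroup is a fiber product over a group $G$ as in part (III). The method was developed by Bass and Lubotzky \cite{BL} and by Bridson and Grunewald \cite{BG}, who found finitely presented examples. Our Lemma \ref{lem:PT} is the group theory underlying those papers. In the opposite direction, finitely generated $3$-manifold groups are Grothendieck rigid \cite{LR,Sun}, and some Kleinian groups are profinitely rigid \cite{BMRS}.

Fiber products also show that the membership and generation problems are unsolvable in products of free groups \cite{Mihailova,Miller71}. Since $\Mod_g$ contains such products, it inherits the unsolvable membership problem and contains subgroups that are not Grothendieck rigid; see \cite{Bridson} for further decision problems about its subgroups. Those constructions stay inside a subgroup of infinite index. The new point here is to reach the whole mapping class group.

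Stabilizers of finite covers were studied in \cite{DT,Putman}. Banerjee \cite{Banerjee} used infinite quotients of the surface group to show that certain monodromy groups, which are generated by Dehn twists, have infinite index despite having large image modulo each term of the Johnson filtration.

\subsection{Structure of the paper} Section \ref{sec:covers} describes how push subgroups act on covers and defines $\Gamma=\Gamma(G)$. Sections \ref{sec:fg} and \ref{sec:finite} prove Theorem \ref{thm:C}. Section \ref{sec:cor} deduces Theorems \ref{thm:A} and \ref{thm:B} by choosing $G$.

\para{Outline of parts (I) and (II)} Cutting along a curve $a$ leaves two boundary components. Pushing both of them along loops with equal holonomy preserves the cover. When the two are confined to disjoint subsurfaces, these double pushes form a fiber product over $G$, which is finitely generated. Lemma \ref{lem:feet} shows that finitely many such fiber products account for all cover-preserving pushes at $a$. We then show that the quotient of $\Gamma$ by its admissible twists is an abelian quotient of $G$.

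\para{Outline of part (III)} We must extend a homomorphism from $\Gamma$ to a finite group over all of $\Mod_g$. The fiber products let us extend it over full push subgroups (Lemma \ref{lem:psi}). A curve that is not admissible can then be made admissible by a push that the finite group does not detect, and this tells us where to send its twist. We verify the relations of Gervais's presentation one at a time, choosing the pushes to suit each relation.

\section{Covers and push subgroups}\label{sec:covers}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\ge4$ and $M=\Mod_g$. Curves are simple and closed, and are taken up to isotopy. Two curves are \emph{dual} if they have geometric intersection number one. We write $\Sigma\setminus X$ for the complement of a regular neighborhood of $X$. Mapping classes, loops and parallel transports are all composed from right to left, and $[p,q]=pqp^{-1}q^{-1}$. We use the change-of-coordinates principle \cite[\S1.3]{FM} freely.

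\subsection{Admissible curves}
Let $G$ be a discrete group. A \emph{$G$-cover} is a principal $G$-bundle $\xi$ over $\Sigma$. The group $M$ acts on isomorphism classes of $G$-covers, and we write $M[\xi]$ for the stabilizer of $\xi$. The \emph{holonomy} of a loop is parallel transport around it. It lies in the automorphism group of a fiber, which is isomorphic to $G$.

A curve is \emph{admissible} if it is nonseparating and has trivial holonomy. A connected subsurface is \emph{full} if the holonomies of its loops make up all of $G$. Both notions are preserved by $M[\xi]$.

\subsection{Push subgroups}
Let $d$ be an oriented admissible curve, and write $\bar d$ for its reverse. The surface $\Sigma\setminus d$ has boundary components $d^+$ and $d^-$, to the left and right of $d$. Capping $d^+$, $d^-$, or both with disks gives surfaces $\Sigma_d^+$, $\Sigma_d^-$ and $\Sigma_d^\pm$.

The stabilizer $\Stab(d)\le M$ of the oriented curve $d$ is the quotient of $\Mod(\Sigma\setminus d)$ by $\pair{T_{d^+}T_{d^-}^{-1}}$. Define
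\[
\Pi(d),\quad \Pi(\bar d),\quad B(d)
\]
to be the images in $\Stab(d)$ of the kernels of the capping homomorphisms to $\Mod(\Sigma_d^+)$, $\Mod(\Sigma_d^-)$ and $\Mod(\Sigma_d^\pm)$. All three are normal in $\Stab(d)$.

By the Birman exact sequence \cite[\S4.2.5]{FM}, the first kernel is the fundamental group $\pi_1(UT\Sigma_d^+)$ of the unit tangent bundle. It injects into $M$, since $T_{d^-}$ has infinite order in $\Mod(\Sigma_d^+)$. So $\Pi(d)$ is a central extension of the free group $\pi_1(\Sigma_d^+)$ by $\pair{T_d}$, and an element lying over a loop is a \emph{push} of $d^+$ along that loop. The third kernel modulo the first is $\pi_1(UT\Sigma_d^\pm)$, onto which the second surjects. Hence
\[
B(d)=\Pi(d)\,\Pi(\bar d).
\]

\para{The holonomy of a push} Since $d$ is admissible, $\xi$ extends from $\Sigma\setminus d$ to $\Sigma_d^\pm$. One recovers $\xi$ by gluing the fibers over the two caps. We use this gluing to identify the two fibers, and we fix an isomorphism of their automorphism group with $G$.

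An element of $B(d)$ is the end of an isotopy of $\Sigma_d^\pm$, during which the centers of the caps trace out two loops. These are well defined up to homotopy because $\pi_1(\Sigma_d^\pm)$ has trivial center. Their holonomies define homomorphisms
\[
h_+,h_-\colon B(d)\to G.
\]
On $\Pi(d)$, the map $h_-$ is trivial and $h_+$ is the holonomy of the underlying loop. The roles are reversed on $\Pi(\bar d)$. Set
\[
N(d)=\Pi(d)\cap\ker h_+ .
\]
Then $\ker(h_+,h_-)=N(d)N(\bar d)$, and $\gamma N(d)\gamma^{-1}=N(\gamma d)$ for $\gamma\in M[\xi]$.

Let $Z\subset\Sigma\setminus d$ be a connected subsurface containing $d^+$. The pushes along loops in $Z$ form a finitely generated subgroup $\Pi(d;Z)\le\Pi(d)$ supported in $Z$. If $Z$ is full, then $h_+$ maps $\Pi(d;Z)$ onto $G$.

A curve $c$ dual to $d$ gives an arc from $d^-$ to $d^+$. Let $\hol_d(c)\in G$ be the transport along this arc. Thus $c$ is admissible exactly when $\hol_d(c)=1$. The next lemma plays the part that twist-linearity of winding numbers plays in \cite{CS}.

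\begin{lemma}\label{lem:push}
Let $d$ be an oriented admissible curve.
\begin{enumerate}
\item For $p\in B(d)$, the cover $p\cdot\xi$ is obtained from $\xi$ by changing the gluing along $d$. If $h_+(p)=h_-(p)$, then $p\in M[\xi]$.
\item The group $\Pi(d)$ acts transitively on the curves dual to $d$, and
\[
\hol_d(pc)=h_+(p)\hol_d(c)\qquad\text{for }p\in\Pi(d).
\]
\item Let $v$ be a curve disjoint from $d$ with trivial holonomy, and let $p\in\Pi(d)$. Then $pv$ has trivial holonomy and $[p,T_v]\in N(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift the isotopy ending at $p$ to the cover of $\Sigma_d^\pm$. The result is a bundle isomorphism over $p$ that acts on the fibers over the caps by $h_+(p)$ and $h_-(p)$. It therefore changes the gluing by $h_+(p)h_-(p)^{-1}$.

(2) The group $\Stab(d)$ is transitive on the curves dual to $d$. If $c$ is such a curve, then $\Sigma_d^+$ is the union of $\Sigma\setminus(c\cup d)$ and a collar. So every element of $\Mod(\Sigma_d^+)$ comes from an element of $\Stab(d)$ that fixes $c$, and transitivity of $\Pi(d)$ follows. In $\Sigma_d^+$, the arc $pc$ is homotopic to the arc $c$ followed by the loop underlying $p$. This gives the formula.

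(3) The curves $pv$ and $v$ are homotopic in $\Sigma_d^+$. If $p$ is a push along $\ell$, then $T_vpT_v^{-1}$ is a push along $T_v(\ell)$. This loop is obtained from $\ell$ by inserting copies of $v$, so it has the same holonomy.
\end{proof}

\subsection{The subgroup $\Gamma(G)$}
Set $m=g-1$. We need the following features of Gervais's presentation of $M$.

\begin{theorem}[Gervais {\cite[Theorem 1]{Gervais}}]\label{thm:Gervais}
There exist
\begin{itemize}
\item disjoint curves $\mu_1,\dots,\mu_m$ that cut $\Sigma$ into a torus $S$ with $2m$ boundary components,
\item disjoint curves $\beta_1,\dots,\beta_m$, with $\beta_i$ dual to $\mu_i$ and disjoint from $\mu_j$ for $j\ne i$, and
\item a finite set $\cV$ of curves in $S$ whose twists generate the image $M_S$ of $\Mod(S)$ in $M$,
\end{itemize}
such that $M$ has a presentation on the twists about $\cV\cup\{\beta_1,\dots,\beta_m\}$ in which every relation is of one of two kinds:
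\begin{enumerate}
\item[(R1)] a relation involving only twists about curves of $\cV$;
\item[(R2)] the commutation relation for two disjoint curves, or the braid relation for two dual curves.
\end{enumerate}
\end{theorem}

In Gervais's notation, $\cV$ consists of the curves $\beta$, $\alpha_k$ and $\gamma_{k,l}$, and $\mu_i=\gamma_{2i-1,2i}$. His handle and star relations are of kind (R1). That $\cV$ generates $M_S$ is his theorem applied to $S$.

Orient each $\mu_j$. Say that a curve has \emph{type $j$} if it is dual to $\mu_j$ and disjoint from the other $\mu_k$. Such a curve meets $S$ in an arc joining two distinct boundary components. So $M_S$ acts transitively on the curves of type $j$.

Now let $G$ be a finitely presented group with generators $x,y$. Define \emph{labels}
\begin{equation}\label{eq:labels}
q_1=x,\qquad q_2=y,\qquad q_3=xy,\qquad q_j=1\quad(3<j\le m).
\end{equation}
Any $m-1$ of the labels generate $G$. From now on, $\xi$ is the $G$-cover that is trivial over $S$ and has transition $q_j$ across $\mu_j$. The holonomy of a loop based in $S$ is the product of the labels $q_j^{\pm1}$ at its crossings with the $\mu_j$.

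\begin{lemma}\label{lem:full}
Fix $j$. Let $X\subset S$ be a subsurface or a union of curves and arcs. Suppose that $S\setminus X$ is connected and that $X$ is disjoint from $\mu_k$ for all $k\ne j$. Then $\Sigma\setminus(X\cup\mu_j)$ is full.
\end{lemma}

\begin{proof}
This surface is connected. For each $k\ne j$ it contains a based loop that crosses $\mu_k$ once and otherwise stays in $S$. The holonomies of these loops generate $G$.
\end{proof}

Fix dual curves $a,b\subset S$, and orient $a$. Both curves are admissible.

\begin{definition}\label{def:Gamma}
Let $B_\xi=\{p\in B(a): h_+(p)=h_-(p)\}$. We define
\[
\Gamma=\Gamma(G)=\pair{M_S,\ B_\xi}\le M.
\]
\end{definition}

Since $\Sigma\setminus a$ is full, there are isomorphisms
\begin{equation}\label{eq:quotients}
\Pi(a)/N(a)\cong G\qquad\text{and}\qquad B_\xi/N(a)N(\bar a)\cong G.
\end{equation}
The element $(T_aT_b)^3\in M_S$ reverses $a$, so it conjugates $N(a)$ to $N(\bar a)$.

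\begin{lemma}\label{lem:index}
\leavevmode
\begin{enumerate}
\item We have $\Gamma\le M[\xi]$ and $\Gamma\cap\Pi(a)=N(a)$. In particular, $[M:\Gamma]\ge|G|$.
\item We have $M=\pair{M_S,\Pi(a)}$. In particular, $\Gamma=M$ if $G$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $M_S$ fixes $\xi$ because it fixes the labeled curves $\mu_j$. The group $B_\xi$ fixes $\xi$ by Lemma \ref{lem:push}(1), and it contains $N(a)$. If $p\in\Gamma\cap\Pi(a)$, then $pb$ is admissible, so $h_+(p)=1$ by Lemma \ref{lem:push}(2). The bound on the index follows from \eqref{eq:quotients}.

(2) Since $S\setminus a$ is connected, there is a curve of type $j$ that is dual to $a$. It lies both in the $\Pi(a)$-orbit of $b$ and in the $M_S$-orbit of $\beta_j$. So $\pair{M_S,\Pi(a)}$ contains every $T_{\beta_j}$, and Theorem \ref{thm:Gervais} applies.
\end{proof}

\section{Finite generation}\label{sec:fg}

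This section proves parts (I) and (II) of Theorem \ref{thm:C}. In view of Lemma \ref{lem:index}, they amount to the following two statements.

\begin{proposition}\label{prop:fg}
The group $\Gamma$ is finitely generated.
\end{proposition}

\begin{proposition}\label{prop:twists}
If $G$ is perfect, then $\Gamma$ is generated by finitely many twists about admissible curves.
\end{proposition}

\subsection{Separating the two sides of $a$}
The groups $\Pi(a)$ and $\Pi(\bar a)$ do not commute, so $B_\xi$ is not itself a fiber product. We get around this by writing $\Pi(a)$ in terms of pushes in smaller subsurfaces, each of which leaves room to move $a^-$.

The surface $S\setminus a$ is planar, with boundary components $a^\pm$ and $\mu_j^\pm$. Choose $2m$ disjoint arcs in it that join $a^+$ to the components $\mu_j^\pm$, so that the two arcs ending on $\mu_j$ have the same endpoint in $\Sigma$. Extend the arcs radially to the center of the cap of $\Sigma_a^+$. The two arcs ending on $\mu_j$ then form a simple loop $x_j$. Let $y_j$ be the loop that runs along one of these arcs, around $\mu_j$, and back.

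Cutting $S\setminus a$ along the $2m$ arcs leaves an annulus with $a^-$ as one boundary component. So the union of the $x_j$ and the $\mu_j$ is a spine of $\Sigma_a^+$, and $x_1,y_1,\dots,x_m,y_m$ is a free basis of $\pi_1(\Sigma_a^+)$. Let
\[
A_0\le A_j\le\Pi(a)\qquad(1\le j\le m)
\]
be the preimages of $\pair{x_1,\dots,x_m}$ and $\pair{x_1,\dots,x_m,y_j}$.

\begin{lemma}\label{lem:feet}
\leavevmode
\begin{enumerate}
\item The group $\Pi(a)$ is the free product of $A_1,\dots,A_m$ amalgamated over $A_0$, and $h_+(A_0)=G$.
\item The group $N(a)$ is generated by the subgroups $N_j=N(a)\cap A_j$ for $1\le j\le m$.
\item For $1\le j\le m$, there is a finitely generated subgroup $A_j'\le\Pi(\bar a)$ that commutes with $A_j$ and satisfies $h_-(A_j')=G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A central extension of a free group splits, so $\Pi(a)\cong\pi_1(\Sigma_a^+)\times\Z$. The amalgam can be read off from the free basis. The loop $x_j$ has holonomy $q_j^{\pm1}$, so $h_+(A_0)=G$.

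(2) Write $p\in N(a)$ as $p_1\cdots p_r$, with each $p_i$ in some $A_j$. Choose $w_i\in A_0$ with $h_+(w_i)=h_+(p_1\cdots p_i)$, taking $w_0=w_r=1$. Then $p$ is the product of the elements $w_{i-1}p_iw_i^{-1}$, and each of these lies in some $N_j$.

(3) Let $Z_j\subset\Sigma\setminus a$ be a thin neighborhood of the union of $a^+$, the $2m$ arcs, and $\mu_j$. Then $A_j=\Pi(a;Z_j)$. The complement $Z_j'$ of $Z_j$ is obtained from the annulus above by gluing together, for each $k\ne j$, its two boundary arcs along $\mu_k$. So $Z_j'$ is connected and contains $a^-$. For each $k\ne j$ it contains a based loop that crosses $\mu_k$ once and crosses no other $\mu_l$. Thus $Z_j'$ is full, and we take $A_j'=\Pi(\bar a;Z_j')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fg}]
Consider the fiber product
\[
D_j=\{(p,q)\in A_j\times A_j' : h_+(p)=h_-(q)\}.
\]
It is finitely generated by Mihailova's argument \cite{Mihailova}, which we recall. Since $G$ is finitely presented, $N_j$ is the normal closure in $A_j$ of a finite set $R$. Choose finitely many elements of $D_j$ whose projections generate $A_j$ and $A_j'$. Together with $R\times1$, they generate a subgroup that contains $N_j\times1$ and surjects onto $A_j'$. That subgroup is $D_j$.

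By Lemma \ref{lem:feet}(3), the rule $(p,q)\mapsto pq$ is a homomorphism $D_j\to B_\xi$. Let $\Gamma_0\le\Gamma$ be generated by $M_S$ and the images of $D_1,\dots,D_m$. It is finitely generated. It contains $N(a)$ by Lemma \ref{lem:feet}(2), and hence also the $M_S$-conjugate $N(\bar a)$. Since $D_1$ surjects onto $B_\xi/N(a)N(\bar a)\cong G$, the group $\Gamma_0$ contains $B_\xi$. So $\Gamma_0=\Gamma$.
\end{proof}

\subsection{Moving to other curves}
Let $\cA$ be the $\Gamma$-orbit of the oriented curve $a$. It consists of admissible curves and is closed under reversal of orientation.

\begin{lemma}\label{lem:orbit}
\leavevmode
\begin{enumerate}
\item Let $d\in\cA$. Then $\Sigma\setminus d$ is full, $T_d\in\Gamma$, and $\Gamma\cap\Pi(d)=N(d)$. Every admissible curve dual to $d$ lies in $\cA$.
\item The set $\cA$ contains every curve in $S$ that does not separate $S$, and every $\mu_j$.
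\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Gamma\le M[\xi]$, we may assume $d=a$, and then only the last claim is new. By Lemma \ref{lem:push}(2), an admissible curve dual to $a$ has the form $pb$ with $p\in N(a)$. As $b$ lies in the $M_S$-orbit of $a$, the claim follows.

(2) The curves that do not separate $S$ form the $M_S$-orbit of $a$. For $\mu_j$, choose a curve $c$ of type $j$ dual to $a$. By Lemma \ref{lem:full}, there is $p\in\Pi(a;\Sigma\setminus(a\cup\mu_j))$ with $pc$ admissible. The curve $pc$ is dual to both $a$ and $\mu_j$. Applying (1) twice gives $pc\in\cA$ and then $\mu_j\in\cA$.
\end{proof}

\subsection{Generation by twists}

\begin{proof}[Proof of Proposition \ref{prop:twists}]
Let $\cT$ be generated by those twists about admissible curves that belong to $\Gamma$. It is normal in $\Gamma$. By Proposition \ref{prop:fg}, it suffices to prove $\cT=\Gamma$.

The group $\Mod(S)$ is generated by twists about nonseparating curves and boundary components \cite[Chapter 4]{FM}. These curves are admissible in $\Sigma$, so $M_S\le\cT$. Next, let $d\in\cA$, and let $v$ be an admissible curve disjoint from $d$ with $T_v\in\Gamma$. By Lemmas \ref{lem:push}(3) and \ref{lem:orbit}(1),
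\begin{equation}\label{eq:pushedtwist}
T_{pv}=[p,T_v]\,T_v\in\cT\qquad\text{for all }p\in\Pi(d).
\end{equation}

\para{Step 1: $\cT$ contains $N(a)$} Let $N'$ be generated by $T_a$ and all the commutators $[p,T_v]$ occurring in \eqref{eq:pushedtwist} for $d=a$. Then $N'\le N(a)\cap\cT$. The identity $q[p,T_v]q^{-1}=[qp,T_v][q,T_v]^{-1}$ shows that $N'$ is normal in $\Pi(a)$.

The image of $N'$ in $\pi_1(\Sigma_a^+)$ contains $\ell\,T_v(\ell)^{-1}$ for every loop $\ell$. If $v$ does not separate $\Sigma\setminus a$, we can take $\ell$ to cross $v$ once, and then this element is conjugate to $v^{\pm1}$. It is therefore enough to show that such curves $v$ normally generate the kernel of the holonomy $\pi_1(\Sigma_a^+)\to G$.

The curves $\mu_j$ are of this kind. Killing them leaves the free group on letters $X_1,\dots,X_m$, where a loop maps to the word that records its crossings with the $\mu_j$. Let $c$ be a curve of type $1$ disjoint from $a$. Given a word $w$ in $X_2,\dots,X_m$, choose a push $p\in\Pi(\mu_1;\Sigma\setminus(a\cup\mu_1))$ along a loop that reads $w$. Lemma \ref{lem:push}(2), applied to the cover with labels $X_j$, shows that $pc$ reads $wX_1$. The curve $pc$ is disjoint from $a$ and dual to $\mu_1$, so it does not separate $\Sigma\setminus a$. If $wX_1$ is trivial in $G$, then $pc$ is admissible, and $T_{pc}\in\Gamma$ by Lemma \ref{lem:orbit}.

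The words $wX_1$ that are trivial in $G$ normally generate all relations of $G$. Indeed, one such word exists by \eqref{eq:labels}, and it can be used to eliminate $X_1$. Any relation $w'$ among the remaining letters equals $(w'wX_1)(wX_1)^{-1}$. We conclude that $N'=N(a)$.

\para{Step 2: two commuting handle pushes} By Step 1, $\cT$ contains $M_S$, $N(a)$ and $N(\bar a)$. By \eqref{eq:quotients}, the map $B_\xi\to\Gamma/\cT$ induces a surjection $G\to\Gamma/\cT$. We show that its image is abelian. Since $G$ is perfect, this will finish the proof.

Let $E\subset S$ be a regular neighborhood of $a\cup b$. For a simple arc $\ell$ in $\Sigma\setminus E$ with both ends on $\partial E$, let $\ell'$ and $\ell''$ be the boundary curves of a neighborhood of $E\cup\ell$. Put $H(E,\ell)=T_{\ell'}T_{\ell''}^{-1}$. In $\Sigma_a^\pm$, the torus $E$ becomes a disk containing both caps, and $H(E,\ell)$ drags this disk around $\ell$. So $H(E,\ell)\in B_\xi$, and its image in $G$ is the holonomy of $\ell$, up to inversion.

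Let $S'$ be the genus-two surface obtained by cutting $\Sigma$ along the $\mu_j$ with $j\ne3$. By Lemma \ref{lem:full}, there is $p\in\Pi(\mu_3;\Sigma\setminus(E\cup\mu_3))$ with $p\beta_3$ admissible. By Lemma \ref{lem:push}(1), the cover $\xi'=p^{-1}\cdot\xi$ has the same labels as $\xi$, except that $q_3$ is replaced by $1$. Thus $\xi'$ is trivial over $S'$.

The image $M_{S'}$ of $\Mod(S')$ in $M$ is generated by $M_S$ and $T_{\beta_3}$, by Gervais's theorem for $S'$. Hence $pM_{S'}p^{-1}\le\cT$, by \eqref{eq:pushedtwist} with $d=\mu_3$ and by Lemma \ref{lem:orbit}.

Choose a one-holed torus $E'\subset S'$ disjoint from $E$, and $s\in M_{S'}$ with $s(E)=E'$. Choose arcs $\ell_1$ based on $E$ and $\ell_2$ based on $E'$ so that $E\cup\ell_1$ and $E'\cup\ell_2$ are disjoint, and so that $\ell_k$ crosses $\mu_k$ once and otherwise stays in $S'$. Then $H(E,\ell_1)$ commutes with $H(E',\ell_2)=sH(E,s^{-1}\ell_2)s^{-1}$. Conjugating by $p$, which is the identity on $E$, we find that
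\[
H(E,p\ell_1)\qquad\text{and}\qquad H(E,ps^{-1}\ell_2)
\]
commute modulo $\cT$. Their images in $G$ are the $\xi'$-holonomies of $\ell_1$ and $s^{-1}\ell_2$. Up to inversion and simultaneous conjugation, these are $x$ and $y$. They generate $G$, so $\Gamma/\cT$ is abelian.
\end{proof}

\section{Finite quotients}\label{sec:finite}

In this section $G$ has no nontrivial finite quotient and $H_2(G;\Z)=0$. The main work is the following extension statement.

\begin{proposition}\label{prop:extend}
Every homomorphism $\theta\colon\Gamma\to Q$ to a finite group extends to $M$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:C}(III), assuming Proposition \ref{prop:extend}]
The proposition shows that $\widehat\Gamma\to\widehat M$ is injective. For surjectivity, let $H\le M$ be a finite-index subgroup containing $\Gamma$. Then $H\cap\Pi(a)$ contains $N(a)$ and has finite index in $\Pi(a)$. As $G$ has no proper subgroup of finite index, $H$ contains $\Pi(a)$. So $H=M$ by Lemma \ref{lem:index}(2).
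\end{proof}

We fix $\theta\colon\Gamma\to Q$ for the rest of the section.

\subsection{Extending over push subgroups}

\begin{lemma}[cf.\ \cite{PT,BG}]\label{lem:PT}
Let $N$ be a normal subgroup of a group $A$, with $A/N\cong G$.
\begin{enumerate}
\item Every finite-index subgroup of $A$ surjects onto $G$. Two homomorphisms $A\to Q$ that agree on $N$ are equal.
\item A homomorphism $N\to Q$ whose kernel is normal in $A$ extends to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim holds because $G$ has no proper subgroup of finite index. For the second, the subgroup on which the two homomorphisms agree has finite index and contains $N$.

(2) After dividing by the kernel, we may assume that $N$ is finite. Its centralizer $C$ in $A$ then has finite index, so $C\to G$ is a central extension. We have $H_2(G;\Z)=0$ by assumption, and $H_1(G;\Z)=0$ because $G$ is finitely generated with no finite quotients. So this extension splits. Thus $A\cong N\times G$, and we compose with the projection to $N$.
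\end{proof}

\begin{lemma}\label{lem:psi}
For each $d\in\cA$, there is a unique homomorphism $\psi_d\colon\Pi(d)\to Q$ that agrees with $\theta$ on $N(d)$. For $\gamma\in\Gamma$ and $p\in\Pi(d)$,
\begin{equation}\label{eq:equivariance}
\psi_{\gamma d}(\gamma p\gamma^{-1})=\theta(\gamma)\,\psi_d(p)\,\theta(\gamma)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:PT}(1), and \eqref{eq:equivariance} follows from uniqueness. By conjugation, it suffices to prove existence for $d=a$.

Let $p\in A_j$. By Lemma \ref{lem:feet}(3), there is $q\in A_j'$ with $pq\in B_\xi\le\Gamma$, and $p$ and $pq$ act on $N_j$ by the same conjugation. So the kernel of $\theta|_{N_j}$ is normal in $A_j$. By Lemma \ref{lem:PT}(2), $\theta|_{N_j}$ extends to $A_j$.

These $m$ extensions agree on $N(a)\cap A_0$, hence on $A_0$ by Lemma \ref{lem:PT}(1). By Lemma \ref{lem:feet}(1), they combine to give a homomorphism $\psi_a$ on $\Pi(a)$. It agrees with $\theta$ on $N(a)$ by Lemma \ref{lem:feet}(2).
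\end{proof}

\subsection{Twists about curves that are not admissible}
Let $d\in\cA$, and let $c$ be any curve dual to $d$. By Lemma \ref{lem:push}(2), the elements $p\in\Pi(d)$ with $pc$ admissible form a coset of $N(d)$. For such $p$ we have $T_{pc}\in\Gamma$, by Lemma \ref{lem:orbit}(1). Define
\[
t_d(c)=\psi_d(p)^{-1}\,\theta(T_{pc})\,\psi_d(p)\in Q.
\]
This does not depend on $p$, because $\psi_d=\theta$ on $N(d)$. It is our candidate for the image of $T_c$.

\begin{lemma}\label{lem:t}
Let $d\in\cA$, and let $c$ be dual to $d$.
\begin{enumerate}
\item If $c$ is admissible, then $t_d(c)=\theta(T_c)$.
\item For $\gamma\in\Gamma$, we have $t_{\gamma d}(\gamma c)=\theta(\gamma)t_d(c)\theta(\gamma)^{-1}$.
\item There is a finite-index subgroup $U_d\le\Stab(d)$, independent of $c$, such that
\[
\psi_d(upu^{-1})=\psi_d(p)\quad\text{and}\quad t_d(uc)=t_d(c)\qquad\text{for all }u\in U_d,\ p\in\Pi(d).
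\]
\item Let $Z\subset\Sigma\setminus d$ be a full subsurface containing $d^+$, and let $U\le\Pi(d;Z)$ have finite index. Then there is $p\in U\cap\ker\psi_d$ with $pc$ admissible. For any such $p$, we have $t_d(c)=\theta(T_{pc})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $p=1$ in the definition. Part (2) follows from \eqref{eq:equivariance}.

For (3), consider the pairs $(\psi,t)$ in which $\psi\colon\Pi(d)\to Q$ is a homomorphism and $t$ is a $Q$-valued function on the curves dual to $d$, subject to
\[
t(pc)=\psi(p)\,t(c)\,\psi(p)^{-1}\qquad\text{for all }p\text{ and }c.
\]
The pair $(\psi_d,t_d)$ is one of them, by the definition of $t_d$. There are finitely many such pairs, because $\Pi(d)$ is finitely generated and is transitive on the curves dual to $d$. The group $\Stab(d)$ permutes the pairs, and we let $U_d$ be the stabilizer of $(\psi_d,t_d)$.

For (4), the subgroup $U\cap\ker\psi_d$ has finite index in $\Pi(d;Z)$. So $h_+$ maps it onto $G$ by Lemma \ref{lem:PT}(1), and Lemma \ref{lem:push}(2) provides $p$.
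\end{proof}

\begin{lemma}\label{lem:relations}
Let $d\in\cA$, and let $c$ be dual to $d$.
\begin{enumerate}
\item Let $d'\in\cA$ be disjoint from $d$ and dual to $c$, with $\Sigma\setminus(d\cup d')$ full. Then $t_d(c)=t_{d'}(c)$.
\item Let $v$ be a curve disjoint from $d$, with trivial holonomy and with $T_v\in\Gamma$. If $v$ is disjoint from $c$, then $\theta(T_v)$ and $t_d(c)$ commute. If $v$ is dual to $c$, they satisfy the braid relation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $Z=\Sigma\setminus(d\cup d')$, so that $\Pi(d;Z)\le\Stab(d')$. Apply Lemma \ref{lem:t}(4) with $U=\Pi(d;Z)\cap U_{d'}$. For the resulting $p$,
\[
t_d(c)=\theta(T_{pc})=t_{d'}(pc)=t_{d'}(c).
\]

(2) Choose $p\in\ker\psi_d$ with $pc$ admissible, so that $t_d(c)=\theta(T_{pc})$. The commutator $n=[p,T_v]$ lies in $N(d)$ by Lemma \ref{lem:push}(3). Equation \eqref{eq:equivariance} with $\gamma=T_v$ gives $\psi_d(n)=1$, and hence $\theta(n)=1$. So $T_{pv}=nT_v$ lies in $\Gamma$, and $\theta(T_{pv})=\theta(T_v)$. The twists $T_{pv},T_{pc}\in\Gamma$ satisfy the relation in question, and we apply $\theta$ to it.
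\end{proof}

\subsection{Completing Theorem \ref{thm:C}}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
On the generators of Theorem \ref{thm:Gervais}, set
\[
\Theta(T_v)=\theta(T_v)\quad(v\in\cV),\qquad \Theta(T_{\beta_i})=t_{\mu_i}(\beta_i).
\]
This makes sense because $\mu_i\in\cA$ by Lemma \ref{lem:orbit}(2).

\para{Step 1: $\Theta$ defines a homomorphism} Relations among the twists about $\cV$ hold in $\Gamma$, so they are respected. A relation of kind (R2) between $v\in\cV$ and $\beta_i$ is respected by Lemma \ref{lem:relations}(2) with $d=\mu_i$. It remains to show that $t_{\mu_i}(\beta_i)$ and $t_{\mu_j}(\beta_j)$ commute when $i\ne j$.

The surface $S\setminus(\beta_i\cup\beta_j)$ has genus one. Take a nonseparating curve in it, and form its band sum with $\mu_i^+$ along an arc that misses $\beta_i$ and $\beta_j$. The result is a curve $a'\subset S$ that does not separate $S$, is dual to $\beta_i$, and is disjoint from $\beta_j$. It lies in $\cA$ by Lemma \ref{lem:orbit}(2). Lemmas \ref{lem:full} and \ref{lem:relations}(1) give
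\[
t_{\mu_i}(\beta_i)=t_{a'}(\beta_i).
\]

The arc $\beta_j\cap S$ joins distinct boundary components of $S\setminus a'$, so it does not separate that surface. By Lemma \ref{lem:full}, the subsurface $Z=\Sigma\setminus(a'\cup\beta_j\cup\mu_j)$ is full. Lemma \ref{lem:t}(4) gives $p\in\Pi(a';Z)$ such that $v=p\beta_i$ is admissible and $t_{a'}(\beta_i)=\theta(T_v)$. The curve $v$ is disjoint from $\mu_j$ and $\beta_j$. By Lemma \ref{lem:relations}(2) with $d=\mu_j$, the element $\theta(T_v)$ commutes with $t_{\mu_j}(\beta_j)$.

So $\Theta\colon M\to Q$ is a homomorphism, and it agrees with $\theta$ on $M_S$. Since $M_S$ is transitive on curves of type $j$, Lemma \ref{lem:t}(2) shows that
\begin{equation}\label{eq:typej}
\Theta(T_c)=t_{\mu_j}(c)\qquad\text{for every curve $c$ of type $j$.}
\end{equation}

\para{Step 2: $\Theta=\psi_a$ on $\Pi(a)$} The group $\Pi(a)$ is generated by $T_a$ together with one push along each $x_j$ and each $y_j$. The twist $T_a$ and the pushes along the $y_j$ lie in $M_S\cap N(a)$, where $\Theta=\theta=\psi_a$.

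As the push along $x_j$ we take $u=T_cT_{c'}^{-1}$, where $c$ and $c'$ are the other two boundary curves of a neighborhood of $a^+\cup x_j$ \cite[\S4.2]{FM}. Both have type $j$. Since $\xi$ is trivial over $S$, we have $\hol_{\mu_j}(c)=\hol_{\mu_j}(c')$.

The subsurface $Z=\Sigma\setminus(a\cup\mu_j)$ is full, and $\Pi(\mu_j;Z)\le\Stab(a)$. By Lemma \ref{lem:t}(4), there is
\[
p\in\Pi(\mu_j;Z)\cap U_a\cap\ker\psi_{\mu_j}
\]
with $pc$ admissible. Then $pc'$ is admissible as well. So $pup^{-1}=T_{pc}T_{pc'}^{-1}$ lies in $\Gamma\cap\Pi(a)=N(a)$. Using \eqref{eq:typej} and then $p\in U_a$, we obtain
\[
\Theta(u)=t_{\mu_j}(c)\,t_{\mu_j}(c')^{-1}=\theta(pup^{-1})=\psi_a(pup^{-1})=\psi_a(u).
\]

\para{Step 3: $\Theta=\theta$ on $\Gamma$} By Step 2, the two maps agree on $N(a)$. They agree on $M_S$, and therefore on the conjugate $N(\bar a)$. By \eqref{eq:quotients} and Lemma \ref{lem:PT}(1), they agree on $B_\xi$. Since $\Gamma=\pair{M_S,B_\xi}$, the proof is complete.
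\end{proof}

\section{Choosing the deck group}\label{sec:cor}

Both remaining theorems follow by applying Theorem \ref{thm:C} to groups supplied by the Adian--Rabin construction. We use it in the following form.

\begin{lemma}[{\cite[Lemma 3.6]{Miller92}}]\label{lem:Rabin}
From a finite presentation of a group $K$ and a word $w$ in its generators, one can effectively construct a finite presentation of a group $L_w$, a generating pair of $L_w$, and a homomorphism $K\to L_w$, with the following properties. The image of $w$ normally generates $L_w$. If $w\ne1$ in $K$, the homomorphism is injective.
\end{lemma}

\subsection{Profinite completions}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K$ be Higman's group \cite{Higman}, which is infinite, finitely presented, and without nontrivial finite quotients. Take any $w\ne1$ in $K$. Then $L_w$ is infinite. A homomorphism from $L_w$ to a finite group kills $w$, so it is trivial. In particular, $L_w$ is perfect.

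Let $G$ be the universal central extension of $L_w$. It is infinite and satisfies $H_1(G;\Z)=H_2(G;\Z)=0$. It is finitely presented, since the kernel $H_2(L_w;\Z)$ of $G\to L_w$ is finitely generated. Lifts of the two generators of $L_w$ generate a subgroup that contains $[G,G]=G$. Finally, a finite quotient of $G$ becomes trivial modulo its center, so it is abelian and hence trivial.

Thus all three parts of Theorem \ref{thm:C} apply to $G$, and $\Gamma(G)$ is the required subgroup.
\end{proof}

\subsection{The generation problem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that generators of $\Gamma(G)$ can be computed from a finite presentation $G=\pair{x,y\mid R}$. Let $F$ be the free group on $x,y$. Fix a finite generating set $Y$ of $\Gamma(F)$, and fix $u_x,u_y\in\Pi(a)$ with holonomies $x,y\in F$. These choices do not depend on $R$. We claim that
\[
\Gamma(G)=\pair{\,Y,\ r(u_x,u_y)\ \ (r\in R)\,}.
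\]
The $G$-valued holonomy is the image of the $F$-valued one, so the right side is contained in the left. Conversely, the right side contains the elements of $\Pi(a)$ with trivial holonomy in $F$. It also contains the conjugates of each $r(u_x,u_y)$ by the group $B_\xi$ for $F$, and their holonomies run through all conjugates of $r$. So it contains the group $N(a)$ for $G$. As in the proof of Proposition \ref{prop:fg}, it then contains the groups $N(\bar a)$ and $B_\xi$ for $G$. This proves the claim.

If $G$ is perfect, we can convert these generators into Dehn twists. Enumerate all finite lists of conjugates of $T_a$, together with candidate expressions of each list in terms of the given generators and of the given generators in terms of the list. Test the candidates using the solution of the word problem in $M$. By Theorem \ref{thm:C}(II), the search ends with a finite set of twists about nonseparating curves that generates $\Gamma(G)$.

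Now let $K$ be a finitely presented group with unsolvable word problem; it is necessarily infinite. Given a word $w$, compute a presentation of $L_w$ on its generating pair, and compute its abelianization. If $L_w$ is not perfect, then $w\ne1$. Otherwise, compute a finite set of Dehn twists generating $\Gamma(L_w)$. By Theorem \ref{thm:C}(I), this set generates $M$ when $w=1$, and generates a subgroup of infinite index when $w\ne1$. An algorithm for either problem in the statement would therefore solve the word problem in $K$.
\end{proof}

\begin{thebibliography}{BMRS20}

\bibitem[Ban24]{Banerjee} I.~Banerjee, \emph{A $\pi_1$ obstruction to having finite index monodromy and an unusual subgroup of infinite index in $\Mod(\Sigma_g)$}, preprint, 2024.

\bibitem[BL00]{BL} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. \textbf{151} (2000).

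\bibitem[Bri13]{Bridson} M.~R. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. \textbf{20} (2013).

\bibitem[BG04]{BG} M.~R. Bridson and F.~J. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. \textbf{160} (2004).

\bibitem[BMRS20]{BMRS} M.~R. Bridson, D.~B. McReynolds, A.~W. Reid and R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. \textbf{192} (2020).

\bibitem[CS23]{CS} A.~Calderon and N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. \textbf{25} (2023); arXiv:2002.02472.

\bibitem[DT06]{DT} N.~M. Dunfield and W.~P. Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

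\bibitem[Ger01]{Gervais} S.~Gervais, \emph{A finite presentation of the mapping class group of a punctured surface}, Topology \textbf{40} (2001).

\bibitem[Gros74]{Grossman} E.~K. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. \textbf{9} (1974).

\bibitem[Grot70]{Groth} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970).

\bibitem[Hig51]{Higman} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951).

\bibitem[Irm04]{Irmak} E.~Irmak, \emph{Superinjective simplicial maps of complexes of curves and injective homomorphisms of subgroups of mapping class groups}, Topology \textbf{43} (2004).

\bibitem[LR11]{LR} D.~D. Long and A.~W. Reid, \emph{Grothendieck's problem for $3$-manifold groups}, Groups Geom. Dyn. \textbf{5} (2011).

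\bibitem[Mih58]{Mihailova} K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958).

\bibitem[Mil71]{Miller71} C.~F. Miller III, \emph{On group-theoretic decision problems and their classification}, Ann. of Math. Studies 68, Princeton University Press, 1971.

\bibitem[Mil92]{Miller92} C.~F. Miller III, \emph{Decision problems for groups: survey and reflections}, in Algorithms and classification in combinatorial group theory, MSRI Publ. 23, Springer, 1992.

\bibitem[PT86]{PT} V.~P. Platonov and O.~I. Tavgen', \emph{On the Grothendieck problem of profinite completions of groups}, Dokl. Akad. Nauk SSSR \textbf{288} (1986).

\bibitem[Put23]{Putman} A.~Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem[Rei18]{Reid} A.~W. Reid, \emph{Profinite rigidity}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

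\bibitem[Sal19]{Salter} N.~Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. \textbf{216} (2019).

\bibitem[Sun23]{Sun} H.~Sun, \emph{All finitely generated $3$-manifold groups are Grothendieck rigid}, Groups Geom. Dyn. \textbf{17} (2023).

\end{thebibliography}

\end{document}
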